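\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\osc}{osc}

\title[Aging for KPZ beyond stationarity]{Aging for the Kardar--Parisi--Zhang equation beyond stationarity}
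\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study aging for the KPZ equation started away from stationarity. For deterministic initial data of at most diffusive growth, the correlation of the heights at times $s\le t$ is shown to be comparable to $(s/t)^{1/3}$ times a Brownian persistence probability determined by the data. For data close to a multiple of $\sqrt{|x|}$, we obtain exact asymptotics. In particular, the aging function of flat and sub-diffusive data is asymptotic to $C/a$, which is a sharp form of a prediction of Ferrari and Spohn, and every decay exponent in $(1/3,\infty)$ is attained by some initial condition. For the stationary equation conditioned on its initial profile, we identify the exponent and show that it is larger than $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A system ages when the time it needs to lose its memory grows with the time already elapsed. As in \cite{DMO}, a process $(Y_t)$ is said to \emph{age} with aging function $\rho$ if
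\[
\lim_{s\to\infty}\Corr(Y_s,Y_{as})=\rho(a)\in(0,1)\qquad\text{for all }a>1 .
\]
We are concerned with the Cole--Hopf solution $\cH=\log\mathcal Z$ of the KPZ equation, where
\[
\partial_t\mathcal Z=\tfrac12\partial_x^2\mathcal Z+\mathcal Z\xi,\qquad \mathcal Z(0,\cdot)=\mu .
\]
Here $\xi$ is a space-time white noise and $\mu$ is a positive measure. If $\mu=e^{f(x)}dx$, we write $\cH(0,\cdot)=f$. Deuschel, Moreno Flores and Orenshtein \cite[Theorem 2.4]{DMO} proved that, when $f$ is a two-sided Brownian motion, $\cH(\cdot,0)$ ages with
\[
\rho^{\rm KPZ}(a)=\frac{1+a^{2/3}-(a-1)^{2/3}}{2a^{1/3}}\sim\tfrac12a^{-1/3},\qquad a\to\infty .
\]
They express the covariance through three variances, which requires space-time stationarity. Other initial conditions were left open \cite[Section 4.6]{DMO}. They are the subject of this work.

\subsection{Two-time correlations in the KPZ universality class}

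For times $s\ll t$, Ferrari and Spohn \cite{FS} predicted a covariance of order $s^{2/3}$ for narrow wedge data and of order $s^{4/3}t^{-2/3}$ for flat data. The first prediction was proved for last-passage percolation in \cite{FO,BG} and for the KPZ equation in \cite{CGH}. The same order holds for random diffusive data, averaged over their law \cite{BS}.

The flat case is more delicate, as the covariance comes from a rare event. For exponential last-passage percolation with $s/t$ bounded below, Basu, Ganguly and Zhang \cite{BGZ} proved the predicted lower bound, and the upper bound up to a factor $\exp(C\log^{5/6}(t/s))$. That loss came from a Brownian comparison for the Airy process, which has since been sharpened \cite{Da}. For the inverse-gamma polymer, Shen \cite{Sh} proved the upper bound up to a factor $\log^{100}(t/s)$. These are the results closest to ours. The flat exponent was conjectured for the KPZ equation in \cite{CGH}, and for all deterministic sub-diffusive data in \cite{BGZ}. Both \cite{BGZ} and \cite{BS} expect a different behavior for a frozen diffusive profile. The recent work \cite{CP} treats another regime, in which the times are fixed and the spatial separation is large.

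\subsection{Summary of results}

Theorem \ref{thm:main} determines the correlation up to constants for all $2\le s\le t$ and all data of at most diffusive growth, without any regularity assumption. Theorem \ref{thm:exact} gives exact asymptotics for square-root profiles and their lower-order perturbations. For flat data it reads
\[
\Cov(\cH(s,0),\cH(t,0))=(c(s)+o(1))\,s^{4/3}t^{-2/3},\qquad t/s\to\infty,
\]
uniformly in $s\ge2$. To our knowledge, the existence of this limit was not known for any flat KPZ model. Theorem \ref{thm:quenched} returns to the setting of \cite{DMO} and shows that the exponent $1/3$ is replaced by one larger than $1$ when the initial profile is frozen. We do not study the regime $a\downarrow1$, for which see \cite{FO,CGH,BS}.

\subsection{A warm up}

The height $\cH(s,0)$ essentially depends on the noise in a box of height $s$ and width $s^{2/3}$. This box affects $\cH(t,0)$ only if the polymer ending at $(t,0)$ visits it. The polymer selects its starting point by roughly maximizing the sum of the initial profile and of a process which is Brownian up to distance $t^{2/3}$. Hence, a visit requires this sum to stay below its value near the origin between the distances $s^{2/3}$ and $t^{2/3}$. The following observation takes the place of the covariance-to-variance reduction.

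\begin{lemma}\label{lem:warm}
\textup{(a)} Let $X,Y\in L^2$, where $X$ is centered and depends only on the noise in a region. If $Y'$ is obtained from $Y$ by resampling the noise in that region, then $\Cov(X,Y)=\E[X(Y-Y')]$.

\textup{(b)} If $\beta\ge1$, $q\in[0,1]$ and $e^{\beta x'}\ge(1-q)e^{\beta x}$, then $(x-x')_+\le(1+x_++x'_-)\,q$.
\end{lemma}

\begin{proof}
In (a), $X$ and $Y'$ are independent. In (b), $v=(x-x')_+$ satisfies $q\ge1-e^{-v}\ge v/(1+v)$ and $v\le x_++x'_-$.
\end{proof}

The heuristic above, and the idea of conditioning on the later noise and using the FKG inequality, come from \cite{FS,BG,BGZ}. We use the Gibbs resampling method of \cite{CH}. The stability of persistence probabilities under lower-order changes of the barrier, and its treatment by a change of measure, go back to \cite{Uc,AD}. The main new points are comparisons of persistence events for the KPZ line ensemble which lose only constants, a pointwise bound on the influence of a box, and the limit theorems of Section \ref{sec:exact}.

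\section{Aging beyond stationarity}

Let $Z(r,z;t,y)$ be the Green's function of the stochastic heat equation. Wu \cite{Wu} proved that
\begin{equation}\label{eq:Wu}
T^{-1/3}\Big(\log Z(Tr,T^{2/3}z;Tt,T^{2/3}y)+\tfrac{T(t-r)}{24}\Big)\Rightarrow\cL(r,z;t,y),\qquad T\to\infty,
\end{equation}
locally uniformly. Up to factors $2^{1/3}$, $\cL$ is the directed landscape of \cite{DOV}. Throughout, $W$ is a standard two-sided Brownian motion.

\subsection{The aging function}

We start by recording a routine consequence of \eqref{eq:Wu}. It contains \cite[Theorem 2.4]{DMO}, apart from the explicit formula.

\begin{proposition}\label{prop:limit}
Let $\cH(0,\cdot)=f$ be continuous and independent of $\xi$. Suppose that $f_s(z)=s^{-1/3}f(s^{2/3}z)$ converges in law, locally uniformly, to $f_\infty$, and that $\sup_z|f_s(z)|/(1+|z|)$ is bounded in $L^5$. Put $\fh(t)=\sup_z\{f_\infty(z)+\cL(0,z;t,0)\}$. Then, for $a>1$ and $x,y\in\R$,
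\[
\lim_{s\to\infty}\Corr(\cH(s,x),\cH(as,y))=\rho_{f_\infty}(a):=\Corr(\fh(1),\fh(a))<1 .
\]
\end{proposition}

\subsection{Diffusive initial data}

Given $s\le t$, let $\ell=s^{2/3}$, $J=\lfloor\log_2(t/s)^{2/3}\rfloor$ and
\[
K_i=1\vee(2^i\ell)^{-1/2}\log\mu([-2^{i+2}\ell,2^{i+2}\ell]),\qquad i\ge0 .
\]

\begin{definition}\label{def:diff}
A deterministic measure $\mu$ is \emph{$K$-diffusive at $(s,t)$} if $\mu([-\ell/2,\ell/2])\ge e^{-K\sqrt\ell}$ and
\[
\sum_{0\le i\le j}K_i^2+\sum_{i\ge0,\ |i-J|\le j}K_i^2\le K(j+1)\qquad\text{for all }j\ge0 .
\]
\end{definition}

If $\mu([-\frac12,\frac12])>0$ and $\mu([-x,x])\le e^{C\sqrt x}$ for $x\ge1$, then one value of $K$ works for all $1\le s\le t$. This covers narrow wedge data, flat data, and every continuous $f\le C(1+\sqrt{|x|})$. The averaged form of the definition also accommodates Brownian sample paths. Define the persistence probability
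\[
\pi_\mu(s,t)=\p\Big[W(k\ell)+\log\mu([(k-1)\ell,(k+1)\ell])\le0\ \text{ for all integers }1\le|k|\le(t/s)^{2/3}\Big].
\]

\begin{theorem}\label{thm:main}
Let $2\le s\le t$ and let $\mu$ be $K$-diffusive at $(s,t)$. Then $\Var\cH(s,0)\asymp s^{2/3}$, $\Var\cH(t,0)\asymp t^{2/3}$ and
\[
\Corr(\cH(s,0),\cH(t,0))\asymp(s/t)^{1/3}\,\pi_\mu(s,t),
\]
where the implied constants depend only on $K$.
\end{theorem}

\subsection{Square-root profiles}

The deterministic profiles which are invariant under the $3:2:1$ scaling are $f_\kappa(x)=\kappa_\pm\sqrt{|x|}$ for $\pm x\ge0$, with $\kappa_\pm\in\R$. For $u\in\R$, let $\theta(u)$ be the lowest Dirichlet eigenvalue of $-\frac12(\partial_x^2-x\partial_x)$ on $(-\infty,-u)$. This is Breiman's exponent \cite{Br}. It increases continuously from $0$ to $\infty$. The eigenfunctions $-x$ and $x^2-1$ give $\theta(0)=\frac12$ and $\theta(1)=1$.

\begin{theorem}\label{thm:exact}
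Let $\cH(0,\cdot)=f$ be continuous, with $f(x)=f_\kappa(x)+O(1+|x|^\gamma)$ for some $\gamma<\frac12$. Let $\Theta=\theta(\kappa_+)+\theta(\kappa_-)$.

\textup{(a)} There is a function $c_f$, bounded away from $0$ and $\infty$, such that, uniformly in $s\ge2$,
\[
\Cov(\cH(s,0),\cH(t,0))=(c_f(s)+o(1))\,s^{2/3}(s/t)^{2\Theta/3},\qquad t/s\to\infty .
\]

\textup{(b)} The process $\cH(\cdot,0)$ ages with aging function $\rho_{f_\kappa}$, and there is $C_\kappa\in(0,\infty)$ such that
\[
\rho_{f_\kappa}(a)\sim C_\kappa\,a^{-(1+2\Theta)/3},\qquad a\to\infty .
\]
\end{theorem}

\begin{remark}
For $\kappa_\pm=0$ the exponent is $1$, as conjectured in \cite{FS,CGH,BGZ}. For $f(x)=\sqrt{|x|}$ it is $5/3$. As $\kappa$ varies, it takes every value in $(1/3,\infty)$. Part (b) is also a statement about the KPZ fixed point started from $f_\kappa$.
\end{remark}

\subsection{The stationary equation with a frozen profile}

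Let $B$ be a two-sided Brownian motion independent of $W$ and $\xi$. Mallein and Mi{\l}o\'s \cite{MM} proved that there is a constant $\theta_*>\frac12$ such that, almost surely,
\begin{equation}\label{eq:MM}
\p[W+B\le1\text{ on }[0,N]\mid B]=N^{-\theta_*+o(1)},\qquad N\to\infty .
\end{equation}

\begin{theorem}\label{thm:quenched}
Let $\cH(0,\cdot)=B$. As $t/s\to\infty$,
\[
\Corr(\cH(s,0),\cH(t,0)\mid B)=(s/t)^{(1+4\theta_*)/3+o(1)},
\]
where $o(1)$ tends to zero in probability, uniformly in $s\ge2$.
\end{theorem}

\section{Open problems}

\subsection{Constants}
Our proof does not give a closed formula for $C_\kappa$, even for flat data. We also do not know whether Theorem \ref{thm:quenched} holds almost surely for fixed $s$.

\subsection{Faster growth}
Profiles such as $|x|^u$ with $u>\frac12$ are not covered. They drive the polymer beyond the distance $t^{2/3}$, and we expect super-polynomial decay.

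\subsection{Other models}
The three theorems should hold for last-passage percolation and the inverse-gamma polymer. A proof would need discrete versions of the Cameron--Martin arguments below.

\section{Proofs for persistence probabilities}

\subsection{Known facts}

We write $p_t$ for the heat kernel.

\smallskip\noindent
(F1) \cite{AKQ,AJRS} The field $Z$ is continuous and positive, satisfies the Chapman--Kolmogorov identity, is independent over disjoint time intervals and is totally positive in $(z,y)$. The law of $Z(r,z;t,y)/p_{t-r}(y-z)$, as a field, is invariant under translations, reflections and shears. Its positive and negative moments are bounded for $t-r\le2$. The point-to-point polymer measure $Q$ is a Markov measure on continuous paths. For a Borel set $E$ of paths, $Z\,Q(E)$ is the $L^2$ limit of the Feynman--Kac integrals over $E$ with mollified noise; this extends from cylinder sets by a monotone class argument. Hence $Z\,Q(E)$ only depends on the noise in a closed region containing the paths of $E$. Also, by \cite{Pi}, increasing functionals of $Z$ are nonnegatively correlated (FKG).

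\smallskip\noindent
(F2) For $\tau\ge1$, let $L_1(x)=\tau^{-1/3}(\log Z(0,0;\tau,\tau^{2/3}x)+\tau/24)$. The process $L_1(x)+x^2/2$ is stationary. Uniformly in $\tau$, we have $\|L_1(0)\|_p\le C_p$ \cite{CG1,CG2}, and the oscillation of $L_1(x)+x^2/2$ on an interval of length $d$ has $L^p$ norm at most $C_p\sqrt d$. This is \cite[Theorem 1.3]{CGH} for $d\le1$, and follows by stationarity for $d>1$.

\smallskip\noindent
(F3) \cite[Theorem 2.15]{CH} There is a continuous process $L_2$ with the following property. Given $L_2$ and the values of $L_1$ outside a bounded interval, the law of $L_1$ on that interval is the Brownian bridge law reweighted by
\[
\mathcal W_\tau(X)=\exp\Big(-\tau^{2/3}\int e^{\tau^{1/3}(L_2-X)}\,dx\Big).
\]
Since $\mathcal W_\tau$ is increasing, this law stochastically dominates the free bridge. If $\varphi\ge0$ is compactly supported and piecewise smooth, and $\Phi\ge0$, the Cameron--Martin formula gives
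\begin{equation}\label{eq:CM}
\E\,\Phi(L_1)=\E\Big[\Phi(L_1+\varphi)\,e^{-\int\varphi'dL_1-\frac12\int\varphi'^2+\Lambda}\Big],\quad
\Lambda=\tau^{2/3}\!\int(1-e^{-\tau^{1/3}\varphi})e^{\tau^{1/3}(L_2-L_1)}\ge0 .
\end{equation}

\smallskip\noindent
(F4) \cite{QS,Vi,AH} As $\tau\to\infty$, $(L_1,L_2)$ converges in law, locally uniformly, to the top two curves of a rescaled parabolic Airy line ensemble. These curves are strictly ordered.

\subsection{Notation}

Unless stated otherwise, $s\ge1$, $t\ge2s$, and $\mu$ is $K$-diffusive at $(s,t)$. Put
\[
\ell=s^{2/3},\quad\beta=s^{1/3},\quad\tau=t-s,\quad N=(\tau/s)^{2/3},\quad\jb y=1+|y| .
\]
Fix $\frac14\le\gamma<\alpha<\frac12$ and $\eta>0$ with $(1+\eta)(1+\alpha)<\frac32$; then $\alpha+\eta<\frac12$. Constants $c,C$ may depend on $K$ and on these exponents, but not on $s,t$. The letter $k$ always denotes an integer.

Let $g_k=\beta^{-1}\log\mu([(k-1)\ell,(k+1)\ell])$, and let $\bar g(y)=K_i2^{i/2}$ for $2^i\le y<2^{i+1}$. Then $|g_0|\le C$ and $g_k\le\bar g(|k|)$ for $k\ne0$. Since $K_i^2\le K(1+\min(i,|i-J|))$,
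\begin{equation}\label{eq:env}
\bar g(y)\le C\min\big(y^{1/2+\eta},(Ny)^{1/4}\big)\ \text{ for }y\le N,\qquad \bar g(y)\le Cy/\sqrt N\ \text{ for }y\ge N .
\end{equation}
By scaling, $\p[W\le-\bar g\text{ on }[2^i,2^{i+1}]]\ge e^{-CK_i^2}$. Harris' inequality and Definition \ref{def:diff} then give
\begin{equation}\label{eq:harris}
\p\big[W\le-\bar g\text{ on }[1,a]\cup[N/a,N]\big]\ge ca^{-C},\qquad1\le a\le N .
\end{equation}
Let $\pi_\pm=\p[W(k)+g_{\pm k}\le0,\ 1\le k\le N]$ and $\pi=\pi_+\pi_-$. Then $\pi\ge cN^{-C}$. Also $\pi\asymp\pi_\mu(s,t)$, by Harris' inequality and $N\le(t/s)^{2/3}\le2N$.

The noise after time $s$ enters through
\[
S(y)=\beta^{-1}\log\frac{Z(s,\ell y;t,0)}{Z(s,0;t,0)},\qquad\tilde S(y)=S(y)+\frac{y^2}{2N^{3/2}},\qquad
\omega=1\vee\sup_k\ \jb k^{-1/8}\osc_{[k-1,k+1]}\tilde S .
\]
We realize $S$ as $S(y)=\sqrt N(L_1(y/N)-L_1(0))$. By (F2), the oscillation of $\tilde S$ on an interval of length $d$ has $L^p$ norm at most $C_p\sqrt d$.

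\subsection{Brownian barriers}

\begin{lemma}\label{lem:BM}
Let $1\le M\le N$, let $I\subset[1,M]$ be a finite set or a closed interval, and let $b\ge-C_0\bar g$ be continuous on $I$ (the value $+\infty$ is allowed if $I$ is finite). Let $\cA=\{W\le b\text{ on }I\}$. With constants depending on $C_0$:

\textup{(a)} $\E[\sup_{[0,m]}|W|\mid\cA]\le C\min(m^{1/2+\eta},(Nm)^{1/4})$ for $1\le m\le N$.

\textup{(b)} $\p[W(y)\le b(y)+d(y^\alpha+y(NM)^{-1/4})\text{ on }I]\le C_d\,\p[\cA]$ for $d\ge0$.
\end{lemma}

\begin{proof}
(a) By approximation, we may take $I$ finite. Under $\p[\,\cdot\mid\cA]$, the finite-dimensional densities on grids containing $I$ satisfy the FKG lattice condition. Hence increasing functionals of the path are nonnegatively correlated under this measure.

Let $\varphi(y)=C\min(y,y^{1/2+\eta},(Ny)^{1/4})$, with $C$ so large that $\varphi-1\ge C_0\bar g$ on $[1,N]$. Let $V^*$ be $\varphi-1$ plus a three-dimensional Bessel process started at $1$. The law of $V^*$ on $[0,N]$ has the following density with respect to the law of $V=-W$:
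\[
\exp\Big(\int_0^N\varphi'dV-\tfrac12\int_0^N\varphi'^2\Big)\,\big(V(N)-\varphi(N)+1\big)\,\one\{V>\varphi-1\text{ on }[0,N]\}.
\]
It vanishes off $\cA$. It is increasing in $V$, as $\varphi$ is concave and increasing, so that $\int\varphi'dV=\varphi'(N)V(N)+\int V\,(-\varphi'')$ is increasing. Therefore $V^*$ dominates $V$ conditioned on $\cA$, and $\E[\sup_{[0,m]}V\mid\cA]\le\varphi(m)+C\sqrt m$. Finally, $\E[\sup_{[0,m]}W\mid\cA]\le\sqrt m$ by Harris' inequality.

(b) Let $\psi(y)=d(\min(y,y^\alpha)+y(NM)^{-1/4})$ and $\cA'=\{W\le b+\psi\text{ on }I\}$. By the Cameron--Martin formula and Jensen's inequality,
\[
\p[\cA]=\p[W+\psi\in\cA']\ge\p[\cA']\exp\Big(\E\Big[\int_0^M\psi'dW\,\Big|\,\cA'\Big]-\tfrac12\int_0^M\psi'^2\Big).
\]
The last integral is bounded. Integrating by parts and applying (a) to $\cA'$, the conditional expectation is at least $-C_d(1+\int_1^\infty y^{1/2+\eta}y^{\alpha-2}dy)$, which is finite.
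\end{proof}

\subsection{Transfer to the line ensemble}

Let $\mathcal G_n$ be generated by $L_2$ and by $L_1(y/N)$, $|y|\notin(n,N)$.

\begin{lemma}\label{lem:up}
For $n,d\ge1$ and $E\in\mathcal G_n$,
\begin{equation}\label{eq:up}
\p\big[E,\ S(k)+g_k\le d|k|^\gamma\text{ for }n\le|k|\le N\big]\le C(nd)^C\,\pi\,\p[E]^{1/2}.
\end{equation}
Moreover, for every $q$, and with an exponent $C$ which does not depend on $q$,
\begin{equation}\label{eq:up2}
\E\big[\omega^q;\ S(k)+g_k\le d|k|^\gamma\text{ for }1\le|k|\le N\big]\le C_q\,d^C\pi .
\end{equation}
The bound \eqref{eq:up2} also holds with $W$ in place of $S$ and $\tilde S$.
\end{lemma}

\begin{proof}
If $n\ge N$, then \eqref{eq:up} follows from $\pi\ge cN^{-C}$. Otherwise, put
\[
u=n+d+\sum_\pm\big(|S(\pm n)|+|S(\pm N)|/\sqrt N\big),
\]
so that $\|u\|_p\le C_pnd$. By the Cauchy--Schwarz inequality, it suffices to bound the probability of the barrier event given $\mathcal G_n$ by $Cu^C\pi$. The event is decreasing. By (F3), we may thus replace $S$ on $[n,N]$ and $[-N,-n]$ by independent Brownian bridges. We treat the first one.

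Let $a=(4u)^{\max(4,1/(\alpha-\gamma))}$ and $M=N/a$. If $M<a$, then $\pi_+\ge cu^{-C}$ and there is nothing to prove. So let $a\le k\le M$. The linear interpolation of the endpoints of the bridge is at least $-u-4uk/\sqrt N$ at $k$. Also $u+dk^\gamma\le k^\alpha$ and $4u/\sqrt N\le(NM)^{-1/4}$. On $[n,M]$, the centered bridge has density at most $\sqrt2$ with respect to $W-W(n)$, and this process is independent of $\{W(n)\le0\}$. The probability is therefore at most
\[
2\sqrt2\;\p\big[W(k)+g_k\le k^\alpha+k(NM)^{-1/4},\ a\le k\le M\big]\le C\,\p[W(k)+g_k\le0,\ a\le k\le M],
\]
by Lemma \ref{lem:BM}(b). By Harris' inequality and \eqref{eq:harris}, this is at most $Ca^C\pi_+$. This proves \eqref{eq:up}.

The event $\{\omega>r\}$, $r\ge1$, is the union of the events $\{\osc_{[k-1,k+1]}\tilde S>r\jb k^{1/8}\}\in\mathcal G_{|k|+1}$. These have probability at most $C_p(r\jb k^{1/8})^{-p}$ for every $p$. Summing \eqref{eq:up} over $k$ gives \eqref{eq:up2}. The same proof applies to $W$.
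\end{proof}

\begin{lemma}\label{lem:cont}
Let $F$ be continuous, with $|g_k-F(y)|\le K|k|^\gamma$ whenever $k\ne0$ and $|y-k|\le1$. Then $\pi\asymp\p[W+F\le0\text{ on }1\le|y|\le N]$.
\end{lemma}

\begin{proof}
The last event implies $W(k)+g_k\le K|k|^\gamma$ for $1\le|k|\le N$, so its probability is at most $C\pi$ by Lemma \ref{lem:BM}(b). Conversely, by \eqref{eq:up2}, the event defining $\pi$ occurs together with $\omega(W)\le C$ with probability at least $\pi/2$. In that case $W+F\le C|y|^\gamma$ on $1\le|y|\le N$. Apply Lemma \ref{lem:BM}(b) with $b=-F(\pm\,\cdot)$.
\end{proof}

\begin{lemma}\label{lem:low}
Let $1\le M\le M'$. There is $c>0$ such that, for all $\tau\ge1$ and every Borel set $\cE\subset C[-1,1]$ of paths with $w(0)=0$, $\sup|w|\le M'$ and $w(\pm1)\le-3M$,
\[
\p\big[L_1-L_1(0)\in\cE\text{ on }[-1,1],\ \ L_1(x)-L_1(0)\le-M|x|\text{ for }|x|\ge1\big]\ge c\,\p[W\in\cE].
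\]
\end{lemma}

\begin{proof}
We may assume $M'\ge3M$. In \eqref{eq:CM}, take $\Phi=1$ and let $\tau^{1/3}\varphi$ be a fixed trapezoid equal to $1$ on $[-2,2]$. Jensen's inequality and (F2) show that $\tau^{2/3}\int_{-2}^2e^{\tau^{1/3}(L_2-L_1)}$ has bounded mean. Hence, for a large constant $a$, with probability at least $\frac12$,
\[
L_1(\pm3)\ge-a\qquad\text{and}\qquad\tau^{2/3}\int_{-2}^2e^{\tau^{1/3}L_2}\le e^{\tau^{1/3}a}.
\]
By domination on $[-3,3]$, adding the condition $L_1(\pm2)\ge a+1$ leaves a probability at least $c_1>0$. By (F2), for a large constant $b$, adding further that $L_1(x)+M|x|\le b$ for all $|x|\ge2$ leaves at least $c_1/2$.

On the resulting event, we resample $L_1$ on $[-2,2]$. Write $x_\pm=L_1(\pm2)\in[a+1,b]$. For a free bridge $X$, the pair $u=X(0)$, $w=(X-u)|_{[-1,1]}$ has density
\begin{equation}\label{eq:dens}
\mathsf d(u,w)=\frac{p_1(u+w(-1)-x_-)\,p_1(u+w(1)-x_+)}{p_4(x_+-x_-)}
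\end{equation}
with respect to the product of the Lebesgue and Wiener measures. So, with probability at least $c\,\p[W\in\cE]$, we have $u\in[b+M',b+M'+1]$, $w\in\cE$, and $X$ stays within $1$ of its linear interpolation on $\pm[1,2]$. Such paths satisfy $X\ge a$. Their weight is then at least $e^{-1}$, while the normalizing constant is at most $1$. They also satisfy $X-u\le-3M+1\le-M|x|$ for $1\le|x|\le2$. For $|x|\ge2$ we have $L_1-u\le-M|x|$, since $u\ge b$.
\end{proof}

\section{Proofs for diffusive initial data}

\subsection{The profile at time $s$}

Let $\nu$ be the image of $\mu$ under $z\mapsto z/\ell$, and define
\begin{gather*}
A(z,y)=\beta^{-1}\big(\log Z(0,\ell z;s,\ell y)+\tfrac s{24}\big)+\tfrac12(z-y)^2,\\
h(y)=\beta^{-1}\log\int e^{\beta(A(z,y)-(z-y)^2/2)}\nu(dz),\qquad
\Gamma=\beta^{-1}\log\int e^{\beta(h(y)+S(y))}dy .
\end{gather*}
Then $\cH(s,\ell y)=\beta h(y)-s/24$. Moreover, $\cH(t,0)-\beta\Gamma$ is a constant plus $\log Z(s,0;t,0)$, which is independent of $h$. Hence
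\begin{equation}\label{eq:red}
\Cov(\cH(s,0),\cH(t,0))=s^{2/3}\Cov(h(0),\Gamma).
\end{equation}
By (F1), (F2) and Kolmogorov's criterion on each unit square, there is $R\ge1$, depending on the noise up to time $s$ and with all moments bounded, such that
\begin{equation}\label{eq:R}
|A(z,y)|\le R(1+|z|+|y|)^{1/8},\qquad|A(z,y)-A(z,0)|\le R\jb z^{1/8}|y|^{1/4}\ \text{ if }|y|\le1 .
\end{equation}
We always estimate integrals in $\nu$ by summing over the cells $[k-1,k+1]$. Since $\beta\ge1$, Gaussian sums only contribute factors $e^{C\beta}$. Using $g_0\ge-C$ and $g_k\le C\jb k$, we get for $|y|\le1$ and $b>0$
\begin{equation}\label{eq:h}
-CR\le h(y)\le CR^2,\qquad\int_{|z|>b}e^{\beta(A(z,y)-(z-y)^2/2)}\nu(dz)\le e^{\beta(CR^2-b^2/8)}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
The bounds \eqref{eq:h} hold with $R$ replaced by $R+\sup_z|f_s(z)|/\jb z$, and likewise at time $as$. They show that the squares of the rescaled heights are uniformly integrable, and allow us to restrict $z$ to a compact set. There, \eqref{eq:Wu} and Laplace's method apply. So the rescaled heights converge to $(\fh(1),\fh(a))$, in law and with their second moments. We have $\fh(1)\ge f_\infty(0)+\cL(0,0;1,0)$ and $\fh(a)\ge\fh(1)+\cL(1,0;a,0)$. In each sum, the last term is unbounded above and independent of the first. Thus $\fh(1)$ is not constant and $\fh(a)$ is not an affine function of it.
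\end{proof}

Call $[0,s]\times[-m\ell,m\ell]$ the \emph{$m$-box}, and let $F_m$ be the conditional expectation of $h(0)$ given the noise in it.

\begin{lemma}\label{lem:one}
\textup{(a)} $c\le\Var h(0)\le C$.

\textup{(b)} $\epsilon_\delta:=\sup_{|y|\le\delta}|h(y)-h(0)|\to0$ in $L^2$ as $\delta\to0$, uniformly in $s$ and $\mu$.

\textup{(c)} $\|h(0)-F_m\|_2\le C_pm^{-p}$ for all $m,p\ge1$.
\end{lemma}

\begin{proof}
(a) The upper bound follows from \eqref{eq:h}, which also gives $\p[h(0)\le C]\ge\frac12$. On the other hand, $h(0)\ge-C+\inf_{|z|\le1}A(z,0)$. By (F2), and (F3) on $[-2,2]$, this infimum exceeds any given level with probability bounded below.

(b) For large $b$, on the event $\{R^2\le cb^2\}$, the region $|z|>b$ changes $h$ by at most $2e^{-b}$ on $[-1,1]$. By \eqref{eq:R}, $\epsilon_\delta\le2e^{-b}+C_bR\delta^{1/4}$ on this event. Conclude with $\epsilon_\delta\le CR^2$.

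(c) Let $h'(0)$ be obtained by resampling the noise outside the $m$-box. Let $q$ be the probability that the polymer from $\mu$ to $(s,0)$ leaves the box. By \eqref{eq:h} and Lemma \ref{lem:trans}, $\E q\le C_pm^{-p}$ for all $p$. By (F1) and Lemma \ref{lem:warm}(b), $(h(0)-h'(0))_+\le(1+|h(0)|+|h'(0)|)q$. Symmetry and H\"older's inequality bound $\|h(0)-h'(0)\|_2$, and hence $\|h(0)-F_m\|_2$.
\end{proof}

\subsection{The upper bound}

Let $\Gamma^{(m)}$ be obtained from $\Gamma$ by resampling the $m$-box, and put
\[
D=1\vee\sup_{k\ne0}\frac{S(k)+g_k}{|k|^\gamma}.
\]
For an integer $n\ge1$, define $\Gamma_n$, $\Gamma_n^{(m)}$ and $D_n$ in the same way, restricting $y$ and $k$ to $[-n,n]$. Summing \eqref{eq:up2} over dyadic $d$, we find $p_0$ such that
\begin{equation}\label{eq:key}
\E[\omega^qD^{-p_0}]\le C_q\,\pi\qquad\text{for all }q .
\end{equation}

\begin{lemma}\label{lem:infl}
For each $p\ge1$, there are $C=C(p)$ and random variables $V_m\ge1$, independent of $S$ and with all moments bounded uniformly in $m$, such that
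\[
|\Gamma-\Gamma^{(m)}|\le m^CV_m\,\omega^CD^{-p},\qquad|\Gamma_n-\Gamma_n^{(m)}|\le m^CV_m\,\omega^CD_n^{-p}.
\]
\end{lemma}

\begin{proof}
Let $R'$ be the variable in \eqref{eq:R} for the resampled noise, and $\cR=R+R'+\omega$. View $e^{\beta\Gamma}$ as an integral in $(z,y)$. Restrict it to $|z-k|\le1$ and to $y$ in the unit interval adjacent to $k$ on the side of the origin (either side if $k=0$). This gives $\Gamma\ge g_k+S(k)-C\cR\jb k^{1/8}$, and the same for $\Gamma^{(m)}$. Hence
\begin{equation}\label{eq:GD}
\Gamma,\Gamma^{(m)}\ge-C\cR,\qquad D\le C\cR(1+\Gamma_+).
\end{equation}
Let $Q$ be the measure on paths over $[0,s]$ obtained by sampling $(z,y)$ proportionally to the integrand, and then the polymer from $\ell z$ to $\ell y$. Let $T$ be the event that the path meets the $m$-box. Paths outside $T$ carry the same total weight in both environments. By Lemma \ref{lem:warm}(b),
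\[
(\Gamma-\Gamma^{(m)})_+\le C\cR(1+\Gamma_+)\,Q(T).
\]
Let $O_j$ be the set of $(z,y)$ such that the segment joining $z$ and $y$ meets $[-j,j]$. If $(z,y)\in O_{2j}\setminus O_j$ and $j\ge2m$, the polymer must deviate by $j\ell/2$ to reach the box. By Lemma \ref{lem:trans},
\[
Q(T)\le Q(O_{2m})+\sum_{j=2m,4m,\dots}q_j\,Q(O_{2j}),
\]
where $q_j\in[0,1]$ is independent of $S$ and $\E q_j\le C_rj^{-r}$ for all $r$.

On $O_j$, we have $|z|,|y|\le j+v$, where $v=|z-y|$. Since $S\le\tilde S\le C\omega\jb y^{9/8}$, each cell contributes an exponent at most $C\cR(j+v)^{9/8}-v^2/2$. So the integral over $O_j$ is at most $e^{\beta X_j}$ with $X_j=Cj^2\cR^3$, and $Q(O_j)\le1\wedge e^{X_j-\Gamma}$. Using \eqref{eq:GD},
\[
(1+\Gamma_+)\,Q(O_j)\le C_pX_j^{p+1}(1+\Gamma_+)^{-p}\le C_p\,j^{2p+2}\cR^{4p+3}D^{-p}.
\]
The sum $\sum_jq_jj^{2p+2}$ has bounded moments of all orders. This bounds the positive part of $\Gamma-\Gamma^{(m)}$, and the negative part is symmetric. The proof for $\Gamma_n$ is identical.
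\end{proof}

Write $h(0)-\E h(0)=\sum_md_m$ over $m=1,2,4,\dots$, with $d_1=F_1-\E h(0)$ and $d_m=F_m-F_{m/2}$. By Lemmas \ref{lem:warm}(a), \ref{lem:infl} and \ref{lem:one}(c), and by \eqref{eq:key},
\begin{equation}\label{eq:series}
|\Cov(d_m,\Gamma)|\le m^C\,\E[|d_m|V_m]\;\E[\omega^CD^{-p_0}]\le Cm^{-1}\pi .
\end{equation}
Therefore $\Cov(h(0),\Gamma)\le C\pi$.

\subsection{The lower bound}

\begin{proposition}\label{prop:low}
For every $\varepsilon>0$, there are an event $E_*$ and a random variable $U$, both depending only on $S$, such that $\p[E_*]\ge c_\varepsilon\pi$ and $\E[(\Gamma-U-h(0))^2\mid S]\le\varepsilon$ on $E_*$.
\end{proposition}

\begin{proof}
Let $\cE_0$ be the set of paths $w$ on $[-N,N]$ with $w(0)=0$, $w(k)+g_k\le0$ for $1\le|k|\le N$, and
\[
\omega(w)+N^{-1/2}\sup|w|+\int_{1\le|y|\le N}|y|^{-7/4}|w(y)|\,dy\le M_0 .
\]
Here the oscillations defining $\omega(w)$ are taken within $[-N,N]$. By Lemma \ref{lem:BM}(a) and \eqref{eq:up2}, we can fix $M_0$ so that $\p[W\in\cE_0]\ge\pi/2$. Let $v(y)=\jb y^{1/4}+|y|/\sqrt N$. We claim that, for $w\in\cE_0$, $|y|\le N$ and all $k$,
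\begin{equation}\label{eq:bar}
g_k+w(y)-\tfrac14(k-y)^2\le Cv(y).
\end{equation}
Let $r=|k-y|$. If $|k|\le N$, then $g_k+w(y)\le C+w(y)-w(k)\le C(\jb y^{1/8}+r^{1/8})(1+r)$, and we maximize over $r$. If $|k|>N$, then $g_k+w(y)\le C|k|/\sqrt N\le C(|y|+r)/\sqrt N$ by \eqref{eq:env}, and we do the same. Similarly, $g_k-\frac14(k-y)^2\le C|y|/\sqrt N$ for $|y|\ge N$ and all $k$.

Let $\delta\in(0,1]$ and let $M$ be large. Take a smooth $\chi$ with values in $[0,1]$, equal to $0$ on $[-\delta/2,\delta/2]$ and to $1$ outside $(-\delta,\delta)$. Put $\varphi=M\chi v$ and $\cE=\cE_0-\varphi$. The integral $\int_{-N}^N\varphi'^2$ is bounded by a constant depending on $\delta,M$. Integrating by parts, so is $|\int_{-N}^N\varphi'dw|$ on $\cE_0$. The Cameron--Martin formula gives $\p[W\in\cE]\ge c_{\delta,M}\pi$.

Paths in $\cE$ satisfy $\sup|w|\le CM\sqrt N$ and $w(\pm N)\le-\frac34M\sqrt N$. By Lemma \ref{lem:low} and Brownian scaling, the event
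\[
E_*=\big\{S\in\cE\text{ on }[-N,N],\ \ S(y)\le-M|y|/(4\sqrt N)\text{ for }|y|\ge N\big\}
\]
has probability at least $c_{\delta,M}\pi$. On $E_*$, we have $S\ge-M_0$ on $[-\delta/2,\delta/2]$ and, by \eqref{eq:bar},
\[
g_k+S(y)-\tfrac14(k-y)^2\le-\tfrac M{16}\jb y^{1/4}\qquad\text{for all }k\text{ and all }|y|\ge\delta .
\]
With \eqref{eq:R}, this yields $\int_{|y|>\delta}e^{\beta(h+S)}\le e^{\beta(CR^2-M/16)}$, where $C$ does not depend on $\delta$ or $M$. Let $U=\beta^{-1}\log\int_{-\delta}^\delta e^{\beta S}$, so that $U\ge\log\delta-M_0$. By \eqref{eq:h},
\[
|\Gamma-U-h(0)|\le\epsilon_\delta+\log\big(1+\delta^{-1}e^{CR^2-M/16}\big)\qquad\text{on }E_* .
\]
The right side is independent of $S$. Its $L^2$ norm is small if we first take $\delta$ small, by Lemma \ref{lem:one}(b), and then $M$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variance bounds are Lemma \ref{lem:one}(a), applied at times $s$ and $t$. That lemma only uses $g_0\ge-C$ and $g_k\le C\jb k$, which hold at both scales by \eqref{eq:env}.

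Let $t\ge2s$. Since $h$ is independent of $S$, we have $\Cov(h(0),\Gamma)=\E[\Cov(h(0),\Gamma\mid S)]$. The conditional covariance is nonnegative by FKG. For small $\varepsilon$, it is at least $\frac12\Var h(0)\ge c$ on $E_*$. Together with \eqref{eq:series}, this shows $\Cov(h(0),\Gamma)\asymp\pi$, and \eqref{eq:red} concludes.

Let $s\le t<2s$, so that $\pi_\mu(s,t)\asymp1$. Only the lower bound needs a proof. By FKG, conditioning both heights on the noise up to time $s/2$ does not increase their covariance. The measure $\mu$ is $CK$-diffusive at $(s/2,s)$ and $(s/2,t)$. Let $\Gamma'$ and $\Gamma''$ be the variables $\Gamma$ of these two pairs, built from the same $h$ and from independent processes $S',S''$. Then
\[
\Cov(\cH(s,0),\cH(t,0))\ge(s/2)^{2/3}\,\E[\Cov(\Gamma',\Gamma''\mid S',S'')].
\]
The conditional covariance is nonnegative. It is at least $c$ when both events of Proposition \ref{prop:low} occur, and this has probability at least $c$.
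\end{proof}

\subsection{The frozen Brownian profile}

\begin{proof}[Proof of Theorem \ref{thm:quenched}]
For every $s$, $F(y)=\beta^{-1}B(\ell y)$ is a standard two-sided Brownian motion. We have $K_i\le C+2^{-i/2}\sup_{|y|\le2^{i+2}}|F(y)|$, and the right side is a stationary square-integrable sequence in $i\in\Z$. Apply the maximal ergodic inequality at $i=0$ and, in both directions, at $i=J$. It shows that $\mu$ is $K$-diffusive at $(s,t)$ for a random $K$ which is tight, uniformly in $s,t$. The hypothesis of Lemma \ref{lem:cont} also holds with a tight constant. By that lemma, Lemma \ref{lem:BM}(b) and Harris' inequality,
\[
\pi\asymp\p[W+F\le1\text{ on }[-N,N]\mid F],
\]
with tight constants. By \eqref{eq:MM}, this is $N^{-2\theta_*+o(1)}$. Now apply Theorem \ref{thm:main} conditionally on $B$.
\end{proof}

\section{Proofs for square-root profiles}\label{sec:exact}

Let $f$ be as in Theorem \ref{thm:exact}, with $\gamma\ge\frac14$ without loss of generality. Constants may now depend on $f$. By scaling, $|g_k-f_\kappa(y)|\le C\jb k^\gamma$ for $|y-k|\le1$. With \eqref{eq:R}, this gives
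\begin{equation}\label{eq:hf}
|h(y)-f_\kappa(y)|\le CR^2\jb y^\gamma .
\end{equation}
As in \cite{Br}, consider the stationary Ornstein--Uhlenbeck process $e^{-r/2}W(e^r)$, and let $P_r^u$ be its semigroup killed on leaving $(-\infty,-u)$. It is self-adjoint for the Gaussian measure and has discrete spectrum, with a positive normalized ground state $e_u$. Thus
\begin{equation}\label{eq:spec}
e^{\theta(u)r}P_r^u\to e_u\otimes e_u\quad\text{in operator norm as }r\to\infty .
\end{equation}
In particular, $\pi\asymp N^{-\Theta}$ by Lemma \ref{lem:cont}. Define
\[
\cA_n=\{S+f_\kappa\le0\text{ for }|y|\ge n\},\qquad\cA_n^-=\{S+f_\kappa\le-|y|^\alpha\text{ for }|y|\ge n\}.
\]

\subsection{A local limit theorem}

\begin{lemma}\label{lem:loc}
For each $n$, there is a functional $a_n$, not depending on $s$ or $N$, such that
\[
N^\Theta\,\E[Y(S)\one_{\cA_n}]-a_n(Y)\to0\qquad\text{as }N\to\infty,
\]
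uniformly in $s\ge1$ and in Borel maps $Y:C[-n,n]\to[-1,1]$.
\end{lemma}

\begin{proof}
We may assume $Y\ge0$. Let $W_N(x)=W(Nx)/\sqrt N$ for $|x|\le1$, and set
\begin{gather*}
\mathsf m_N^Y(\cdot)=N^\Theta\,\E\big[Y(W);\ W+f_\kappa\le0\text{ on }n\le|y|\le N,\ W_N\in\cdot\,\big],\\
\mathsf e(Y)=\E\big[Y(W)\,e_{\kappa_+}(W(n)/\sqrt n)\,e_{\kappa_-}(W(-n)/\sqrt n)\big].
\end{gather*}
Fix $\varepsilon\in(0,1)$. Use the Markov property at $\pm n$ and $\pm\varepsilon N$, and \eqref{eq:spec} with $r=\log(\varepsilon N/n)$. We find that the marginal of $\mathsf m_N^Y$ on $\{\varepsilon\le|x|\le1\}$ is, up to an error vanishing uniformly in $Y$, equal to $\mathsf e(Y)$ times a fixed finite measure. The latter is absolutely continuous with respect to Wiener measure. By Lemma \ref{lem:BM}(a), $\mathsf m_N^1$ gives mass at most $C_n\varepsilon^{1/8}$ to $\{\sup_{|x|\le\varepsilon}|w|>\varepsilon^{1/8}\}$ when $\varepsilon N\ge1$. Hence there is a finite measure $\mathsf m$ on $C[-1,1]$, under which $w(\pm1)$ have no atoms, such that
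\begin{equation}\label{eq:weak}
\mathsf m_N^Y-\mathsf e(Y)\,\mathsf m\to0\quad\text{weakly, uniformly in }Y .
\end{equation}

We now apply (F3) on $[-2,2]$. The relevant boundary data are
\[
\zeta=\Big(L_2|_{[-2,2]},\ \ x_\pm=L_1(\pm2),\ \ M=\sup_{|x|\ge2}(L_1+f_\kappa)\Big).
\]
Let $z_\tau$ be the mean of $\mathcal W_\tau$ under the free bridge. By \eqref{eq:dens} and the self-similarity of $f_\kappa$,
\[
N^\Theta\,\E[Y(S)\one_{\cA_n}\mid\zeta]=\frac{\mathsf m_N^Y(\Psi_\tau)}{z_\tau},\qquad
\Psi_\tau(w)=\int_M^\infty\mathsf d(u,w)\,\E\big[\mathcal W_\tau(X);\ X+f_\kappa\le u\text{ on }1\le|x|\le2\big]\,du .
\]
Here $X=u+w$ on $[-1,1]$, and $X$ is extended to $(\pm2,x_\pm)$ by independent bridges, over which the last expectation is taken.

Take any sequence of $(s,N,Y)$ with $N\to\infty$, so that $\tau\to\infty$. By (F4), and (F2) for the tail of the supremum, $\zeta$ converges in law. We realize this convergence almost surely. In the limit, $x_\pm>L_2(\pm2)$. Define $\Psi$ and $z>0$ from the limiting data, with $\mathcal W_\tau$ replaced by $\one\{X>L_2\}$.

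For fixed $w$ and fixed centered bridges, $X(x)$ is strictly increasing in $u$ for $|x|<2$, and $X(x)-u$ is strictly decreasing in $u$ for $|x|>1$. Thus $\min(X-L_2)=0$ for at most one $u$. If $w(\pm1)\ne-\kappa_\pm$, the same is true of $\max_{1\le|x|\le2}(X+f_\kappa-u)=0$. It follows that $z_\tau\to z$, and that $\Psi_\tau(w_\tau)\to\Psi(w)$ whenever $w_\tau\to w$ and $w(\pm1)\ne-\kappa_\pm$. For each realization of the data, the functions $\Psi_\tau$ are uniformly bounded. By \eqref{eq:weak}, almost surely,
\[
N^\Theta\,\E[Y(S)\one_{\cA_n}\mid\zeta]-\mathsf e(Y)\,\mathsf m(\Psi)/z\to0 .
\]
Finally, \eqref{eq:up} gives $N^\Theta\,\p[\cA_n\cap E]\le C_n\p[E]^{1/2}$ for all $E\in\sigma(\zeta)$. The conditional expectations are therefore uniformly integrable, and the lemma holds with $a_n(Y)=\mathsf e(Y)\,\E[\mathsf m(\Psi)/z]$.
\end{proof}

\subsection{Repulsion from the barrier}

\begin{lemma}\label{lem:rep}
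Fix $d\ge1$ and let $\cI=\{S+f_\kappa\le d|y|^\gamma\text{ for }|y|\ge1\}$. Then $\p[\cI\setminus\cA_n^-]=o(\pi)$ as $n\to\infty$, uniformly in $s\ge1$ and $N\ge n$.
\end{lemma}

\begin{proof}
By \eqref{eq:up}, $\p[\cI]\le C_d\pi$. Let $G=\{|\tilde S(y)|\le|y|^{1/2+\eta}\text{ for }|y|\ge n\}$. Its complement is covered by the events $\{\sup_{|y|\le2j}|\tilde S|>j^{1/2+\eta}\}\in\mathcal G_{2j}$, $j=n,2n,4n,\dots$, which have probability at most $C_pj^{-p}$ for every $p$. Hence \eqref{eq:up} gives $\p[\cI\setminus G]=o(\pi)$.

Let $N'=N^{1+\eta}$ and $\psi(y)=2\min(|y|n^{\alpha-1},|y|^\alpha,N'^\alpha)$. For large $n$, if $S\in\cI\cap G$, then $S-\psi\in\cI\cap\cA_n^-$. Indeed, for $n\le|y|\le N'$ we have $d|y|^\gamma-2|y|^\alpha\le-|y|^\alpha$. For $|y|\ge N'$, the parabola alone suffices, because
\[
y^2/N^{3/2}\ge|y|^{2-3/(2+2\eta)}\qquad\text{and}\qquad2-\tfrac3{2+2\eta}>\tfrac12+\eta .
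\]
The function $2N'^\alpha-\psi$ is nonnegative and compactly supported. After rescaling, we use it in \eqref{eq:CM} and drop $\Lambda$:
\[
\p[\cI\cap\cA_n^-]\ge\E\Big[\exp\Big(\int\psi'dS-\tfrac12\int\psi'^2\Big);\ \cI\cap G\Big].
\]
We have $\int\psi'^2\le Cn^{2\alpha-1}$. On $(0,\infty)$, the positive measure $-\psi''$ is supported in $[n,N']$ and gives mass at most $Cj^{\alpha-1}$ to $[j,2j]$. Integrating by parts the contribution of $\tilde S$, we get on $G$
\[
\Big|\int\psi'dS\Big|\le Cn^{\alpha+\eta-1/2}+CN^{(1+\eta)(1+\alpha)-3/2}=o(1).
\]
Thus $\p[\cI\cap\cA_n^-]\ge(1-o(1))\,\p[\cI\cap G]\ge\p[\cI]-o(\pi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exact}}

(a) Fix $\varepsilon>0$. By \eqref{eq:series}, we can choose a dyadic $m$ such that
\[
|\Cov(h(0),\Gamma)-\Cov(F_m,\Gamma)|\le\varepsilon\pi .
\]
Let $Y_n(S)=\Cov(F_m,\Gamma_n\mid S)$. The map $Y_n$ acts on $S|_{[-n,n]}$, and depends on $s$ but not on $N$. Since $|\Gamma_n-\beta^{-1}\log\int_{-n}^ne^{\beta S}|\le\sup_{[-n,n]}|h|$, \eqref{eq:hf} gives $|Y_n|\le C_n$. By Lemma \ref{lem:warm}(a),
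\begin{equation}\label{eq:err}
\Cov(F_m,\Gamma)-\E[Y_n(S)\one_{\cA_n}]=\E[(F_m-\E F_m)\Delta],\qquad
\Delta=\Gamma-\Gamma^{(m)}-(\Gamma_n-\Gamma_n^{(m)})\one_{\cA_n}.
\end{equation}
On $\cA_n$, we have $D\le CD_n$. Lemma \ref{lem:infl} with $p=p_0+1$ then gives $|\Delta|\le C_mV_m\,\omega^CD^{-p_0-1}$, for all $n$. Let
\[
E_r=\{V_m+R+R'+\omega+D\le r\}.
\]
By \eqref{eq:key} and independence, the contribution of $E_r^c$ to \eqref{eq:err} is at most $C_m\pi/r$. Fix $r$ so that this is at most $\varepsilon\pi$.

On $E_r$, we have $|\Delta|\le C_{m,r}$ and $S\in\cI$ with $d=Cr$. To see the latter, compare $S(y)$ with its value at the nearest integer towards the origin. By Lemma \ref{lem:rep} and the independence of $F_m$ and $S$, the contribution of $E_r\setminus\cA_n^-$ is $o(\pi)$ as $n\to\infty$.

On $E_r\cap\cA_n^-$, \eqref{eq:hf} gives $\int_{|y|>n}e^{\beta(h+S)}\le e^{-\beta n^\alpha/2}$ for large $n$, while $\Gamma_n\ge-Cr$. The same holds after resampling, so $|\Delta|\le2e^{-n^\alpha/4}$. As $\p[\cI]\le C_r\pi$, this event also contributes $o(\pi)$.

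We can therefore fix $n$ such that, for all $s$ and all $N\ge n$,
\[
|\Cov(h(0),\Gamma)-\E[Y_n(S)\one_{\cA_n}]|\le3\varepsilon\pi .
\]
By Lemma \ref{lem:loc}, for large $N$ and all $s$, $N^\Theta\Cov(h(0),\Gamma)$ lies within $C\varepsilon$ of a number which does not depend on $N$. Hence it is Cauchy as $N\to\infty$, uniformly in $s$. Call its limit $c_f(s)$. It is bounded away from $0$ and $\infty$ by Theorem \ref{thm:main}. Since $N\sim(t/s)^{2/3}$, \eqref{eq:red} proves (a).

(b) Proposition \ref{prop:limit} applies with $f_\infty=f_\kappa$, and $\rho_{f_\kappa}(a)>0$ by Theorem \ref{thm:main}. So $\cH(\cdot,0)$ ages. For fixed $a$, the proof of that proposition gives
\[
s^{-2/3}\Cov(\cH(s,0),\cH(as,0))\to\Cov(\fh(1),\fh(a)).
\]
Because (a) is uniform in $s$, the limits in $s$ and $a$ can be exchanged. Thus $a^{2\Theta/3}\Cov(\fh(1),\fh(a))$ converges to $\lim_{s\to\infty}c_f(s)\in(0,\infty)$. By scaling, $\Var\fh(a)=a^{2/3}\Var\fh(1)$, and (b) follows.\qed

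\appendix

\section{Estimates on transversal fluctuations}

Let $Q_{z,y}$ be the polymer measure from $(0,\ell z)$ to $(s,\ell y)$. The proof below is the usual dyadic chaining, as in \cite{BSS}.

\begin{lemma}\label{lem:trans}
For $a\in\R$ and $v\ge1$, there is a random variable $q\in[0,1]$, depending on the noise up to time $s$, such that $\E q\le C_pv^{-p}$ for all $p$ and
\[
Q_{z,y}\big(\max X\ge\ell(a+v)\big)\le q\qquad\text{for all }z,y\le a .
\]
The reflected statement also holds.
\end{lemma}

\begin{proof}
Consider first a polymer of duration $u$ from $0$ to $0$. The mean probability that its midpoint exceeds $r\max(u^{1/2},u^{2/3})$ is at most $C_pr^{-p}$. For $u\le2$, this follows from H\"older's inequality and the moment bounds in (F1). For $u\ge2$, apply \eqref{eq:R} to the two halves of the polymer. The quenched probability is then at most $1\wedge e^{CR^2-cr^2}$.

Let $a_0=a$ and $a_{i+1}=a_i+c_0v2^{-i/4}$, with $c_0$ so small that $\sup_ia_i<a+v$. Suppose that $z,y\le a$ and $\max X\ge\ell(a+v)$. By continuity, for some $i$, there is a dyadic interval of length $2^{-i}s$ with $X\le\ell a_i$ at both ends and $X>\ell a_{i+1}$ at its midpoint. By total positivity, the law of the midpoint is stochastically increasing in the endpoints. By the Markov property, the probability of this event is thus at most the probability that the polymer from $\ell a_i$ to $\ell a_i$ over that interval has its midpoint above $\ell a_{i+1}$.

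Let $q$ be the sum of these probabilities, truncated at $1$. It does not depend on $z,y$. For $u=2^{-i}s$, we have $\max(u^{1/2},u^{2/3})\le2^{-i/2}\ell$. Hence $\E q\le C_p\sum_i2^i(v2^{i/4})^{-p}\le C_pv^{-p}$ for $p>4$.
\end{proof}

\end{document}
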